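# The uniform Evans condition implies nonlinear stability of multidimensional viscous shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a planar viscous shock of a symmetric hyperbolic–parabolic system is nonlinearly stable in every dimension $d\ge2$ if it satisfies the uniform Evans condition. We make no assumption on the multiplicities of the characteristics, the glancing set, the type of the shock, or conservation form. The theorem therefore covers undercompressive shocks in dimensions two and three, and slow shocks in magnetohydrodynamics (MHD). After the front is subtracted, the perturbation decays at the heat-kernel rate $t^{-d/4}$. For $d\ge3$, stability holds for perturbations that are only small in $H^s$. We verify the hypotheses for an explicit undercompressive shock and show that the rates are optimal.

## 1. Introduction

### 1.1. Setting

Write $x=(z,y)\in\mathbb R\times\mathbb R^{d-1}$, $d\ge2$, and $\partial_1=\partial_z$. Consider

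$$A^0(W)W_t+\sum_jA^j(W)\partial_jW=\sum_{j,k}B^{jk}(W)\partial_j\partial_kW+G(W)[\nabla W,\nabla W].\tag{1.1}$$

Here $W=(W^I,W^{II})\in\mathbb R^{n-r}\times\mathbb R^r$, the coefficients are smooth, and $G(W)$ is bilinear. The case $r=n$ is allowed. Let $\bar W(z)$ be a stationary solution with limits $W_\pm$ at $\pm\infty$. We make the standard structural assumptions (compare [Z2, Z3]).

**(S1)** $A^0$ is block diagonal, symmetric and positive definite. The blocks $A^j_{11}$ are symmetric, $G^I=0$, and $B^{jk}=\operatorname{diag}(0,b^{jk})$. The symmetric part of $\sum b^{jk}\xi_j\xi_k$ is positive definite for $\xi\ne0$.

**(S2)** At $W_\pm$, all $A^j$ are symmetric and $A^1$ is invertible. At these states no eigenvector of $(A^0)^{-1}\sum\xi_jA^j$, $\xi\neq0$, has vanishing $II$-component.

**(S3)** $A^1_{11}(\bar W)$ is uniformly definite. The profile belongs to a smooth family $\bar W^\delta(z)$ of stationary solutions, with $\delta$ near $0\in\mathbb R^\ell$ and $\bar W^0=\bar W$. For some $\theta_0>0$, the difference $\bar W^\delta-W_\pm$ and all its derivatives are $O(e^{-\theta_0|z|})$ on $\pm z\ge0$. The columns of $\Phi=\partial_\delta\bar W^\delta|_{\delta=0}$ are linearly independent.

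For Lax and undercompressive shocks, $\ell=1$ and the family consists of translates. For overcompressive shocks, $\ell>1$.

Let $u_t=Lu$ be the linearization at $\bar W$, and let $L_\eta$ be the Fourier transform of $L$ in $y$. Put $\zeta=(\lambda,\eta)$ and $U=(u,\partial_zu^{II})$. The equation $(\lambda-L_\eta)u=g$ is equivalent to a system

$$U'=\mathcal G(z,\zeta)U+\mathcal J(z)g\tag{1.2}$$

with $\mathcal J$ bounded. For $\zeta\in\Sigma=\{\operatorname{Re}\lambda\ge0\}\setminus\{0\}$, let $\mathbb E^\pm(\zeta)$ be the space of values at $z=0$ of homogeneous solutions decaying at $\pm\infty$. Define

$$\Gamma:\mathbb E^+\oplus\mathbb E^-\to\mathbb C^{n+r},\qquad\Gamma(U^+,U^-)=U^+-U^-.$$

The modulus of the Evans function is $D(\zeta)=|\det\Gamma|$, computed in orthonormal bases. The *uniform Evans condition* is:

**(D)** $D>0$ on $\Sigma$, and $D(\zeta)\ge c|\zeta|^\ell$ for small $\zeta\in\Sigma$.

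When $\mathbb E^\pm$ extend continuously to $\zeta=0$ in polar coordinates, this is condition (D) of [N]. We do not require such an extension. It can fail for slow MHD shocks [GMWZ2].

### 1.2. Previous results

Zumbrun [Z1, Z2, Z3] proved that (D) implies stability under small $L^1\cap H^s$ perturbations, given two further hypotheses:

- (H4): the characteristics have constant multiplicity.
- (H5): the glancing set is a finite union of smooth pieces with constant branching multiplicity.

He treated Lax and overcompressive shocks for $d\ge2$, with $L^p$ rate $t^{-\frac{d-1}2(1-\frac1p)}$, and undercompressive shocks for $d\ge4$. Guès, Métivier, Williams and Zumbrun [GMWZ1] gave an approach by Kreiss symmetrizers.

Using [GMWZ2], Nguyen [N] weakened (H4) to (H4′), which also allows totally nonglancing crossings and covers fast MHD shocks. He removed (H5) at the price of a factor $t^{1/4}$ in the rates. Without (H5) he needs $d\ge3$, and $d\geq5$ in the undercompressive case.

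Three questions are left open in [N]:

1. Stability when (H4′) and the generalized block structure fail, as for slow MHD shocks. See also [BMZ].
2. Stability of undercompressive shocks for $d=2,3$. See also [HZ, Remark 3].
3. The sharp rates. The conjectured $L^2$ rate is $t^{-d/4}$.

For weak Navier–Stokes shocks there are results without a spectral hypothesis. Wang and Wang [WW] work on $\mathbb R\times\mathbb T^2$. Huang and Xu [HX] work on $\mathbb R^3$ with data in $H^3\cap\dot H^{-1}$ and obtain the rate $t^{-1/4}$. All the whole-space results above require localization or negative Sobolev regularity of the data.

### 1.3. Results

Fix an integer $s\ge[d/2]+2$. Unlabelled norms are $L^2$ norms, and $\langle t\rangle=(1+t^2)^{1/2}$.

**Theorem 1.** *Assume (S1)–(S3), (D) and $d\ge2$. If $\varepsilon=\|W_0-\bar W\|_{L^1\cap H^s}$ is small enough, the solution of (1.1) with data $W_0$ is global. It has the form $W=\bar W^{\delta(t,y)}(z)+V$, where*

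$$\|V(t)\|_{H^s}+\big\||\nabla_y|^{1/2}\delta(t)\big\|\le C\varepsilon\langle t\rangle^{-d/4},\tag{1.3}$$

$$\|W(t)-\bar W\|_{L^p}+\|\delta(t)\|_{L^p}\le C\varepsilon\langle t\rangle^{-\frac{d-1}2(1-\frac1p)},\qquad2\le p\le\infty.\tag{1.4}$$

**Theorem 2.** *Assume (S1)–(S3), (D) and $d\ge3$. If $\varepsilon=\|W_0-\bar W\|_{H^s}$ is small enough, the solution is global and has the same form. The quantity $\|V(t)\|_{H^s}+\|\delta(t)\|_{L^\infty}$ is at most $C\varepsilon$ and tends to $0$. In particular $\|W(t)-\bar W\|_{L^\infty}\to0$.*

**Theorem 3.** *(a) For each $d\ge2$, the system of conservation laws (8.1) has an undercompressive shock that satisfies (S1)–(S3) and (D) and violates (H4′).*

*(b) Consider bounds that are uniform over small data in $L^1\cap H^s$. The exponent in (1.3) is optimal for every shock covered by Theorem 1. The exponents in (1.4) are optimal for the shock in (a).*

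So the conjectured rate $t^{-d/4}$ is correct modulo the front, while in this class of systems it fails for $W-\bar W$ itself. We also show that (D) is equivalent to the linear estimate behind these theorems (Proposition 5.1).

Viscous, resistive MHD in its symmetric nonconservative form satisfies (S1), and satisfies (S2) at noncharacteristic, thermodynamically stable end states [Kaw, GMWZ2]. Theorems 1 and 2 therefore apply to MHD shocks of any family that satisfy (S3) and (D).

As in the earlier general theory, (D) is a hypothesis. See [FS, HLZ] for analytical and numerical verifications of spectral stability. We do not verify (D) for slow MHD shocks. We also do not treat weakly stable fronts, for which (D) fails.

### 1.4. Method

By an ODE argument, (D) bounds the resolvent between exponentially weighted spaces, apart from a singular part along $\Phi$. The weights make the fine structure of the slow modes irrelevant. We remove the weights by comparing $L$ with an operator that is damped inside the shock layer. This gives a global energy estimate without Kreiss symmetrizers, and the linear decay rates follow from that estimate.

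Several ingredients are borrowed.

- The passage from weighted resolvent bounds to space-time bounds goes back to Kato [Kat].
- Comparison with a dissipative problem was used for constant-coefficient hyperbolic boundary problems in [GMWZ3].
- Section 3 refines the damping estimates of [Z2, Z3], which combine Goodman's weights [G1] with Kawashima's compensators.
- Multidimensional front tracking appears in [G2, HoZ] for scalar equations and in [GMWZ4] for the small-viscosity limit.

## 2. Preliminaries

We use three standard facts.

**(F1)** [SK] At each end state there is a bounded measurable skew-symmetric matrix $K_\pm(\xi)$, $|\xi|=1$, such that
$$\operatorname{Re}\Big(K_\pm(A^0)^{-1}\sum\xi_jA^j\,w,\,w\Big)\ge c|w|^2-C|w^{II}|^2.$$

**(F2)** [MZ; GMWZ2, §2] For $\zeta\in\Sigma$ the matrices $\mathcal G_\pm(\zeta)=\mathcal G(\pm\infty,\zeta)$ have no imaginary eigenvalues, and $\dim\mathbb E^++\dim\mathbb E^-=n+r$. Near any $\zeta$, including $0$, there are matrices $T_\pm(z,\zeta)$ such that $U=T_\pm\tilde U$ transforms $U'=\mathcal GU$ into $\tilde U'=\mathcal G_\pm\tilde U$ on $\pm z\ge0$. They are smooth in $\zeta$ and in any further parameters. They, their inverses and their parameter derivatives are bounded in $z$.

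**(F3)** [Kaw; Z2, Z3] Equation (1.1) is locally well posed with $W-\bar W\in C_tH^s$ and $(W-\bar W)^{II}\in L^2_tH^{s+1}$. The solution continues while the perturbation is bounded in $H^s$ and small in $L^\infty$. The linearized equation generates a strongly continuous semigroup $S(t)$ on each $H^k$. As usual, energy identities are justified by mollification.

Choose $0<\theta\le\theta_0/2$ so that $\mathcal G_\pm(0)$ have no eigenvalue $\mu$ with $0<|\operatorname{Re}\mu|\le2\theta$. Set $\omega=e^{-\theta\langle z\rangle}$. For coefficients, the notation $O(\omega^2)$ includes all derivatives. Fix smooth functions $\chi_\pm(z)$ with $\chi_++\chi_-=1$ and $\chi_\pm=1$ for $\pm z\ge1$.

The linearized operator has the form

$$A^0L=\mathcal P+O(\omega^2),\qquad\mathcal P=\sum B^{jk}\partial_j\partial_k-\sum\tilde A^j\partial_j.\tag{2.1}$$

Here $A^0$ and $B^{jk}$ are evaluated at $\bar W$, and the $O(\omega^2)$ term has order zero. The matrix $\tilde A^j$ equals $A^j(\bar W)+O(\omega^2)$ and has the same first block row as $A^j(\bar W)$. Differentiating the profile equation in $\delta$ gives $L_0\Phi=0$.

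Choose $\varphi\in C_c^\infty(\mathbb R;\mathbb R^{\ell\times n})$ with $\int\varphi\Phi\,dz=I$. We always decompose $u$ as

$$u=\Phi\psi+v,\qquad\psi=\pi u:=\mathbf 1_{\{|\nabla_y|\le1\}}\int\varphi\,u\,dz.$$

Let $\|\cdot\|_*$ be the norm dual to $(\|\nabla w\|^2+\|\omega w\|^2)^{1/2}$. For $k\ge1$ define

$$\begin{aligned}
X_k(v)^2&=\|\nabla v\|_{H^{k-1}}^2+\|\nabla v^{II}\|_{H^k}^2+\|\omega v\|^2,& Y_k(f)^2&=\|f\|_{H^k}^2+\|f\|_*^2,\\
E_k(u)^2&=\|v\|_{H^k}^2+\||\nabla_y|^{1/2}\psi\|^2,&\mathcal D_k(u)^2&=X_k(v)^2+\|\nabla_y\psi\|^2,\\
m(u)^2&=\|\omega v\|^2+\|\nabla_y\psi\|^2.
\end{aligned}$$

By Plancherel's theorem, each of these squares is the integral in $\eta$ of the same expression for functions of $z$, with $\nabla=(\partial_z,i\eta)$.

**Convention.** From here through Lemma 6.1 we fix $\eta$ and write $L$ for $L_\eta$. Constants do not depend on $\eta$, so the $L^2$-based estimates also hold on $\mathbb R^d$.

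Note that $\psi=0$ for $|\eta|>1$, and $L\Phi=O(|\eta|\omega^2)$ for $|\eta|\le1$. The definitions therefore give

$$\begin{gathered}
|\pi Lu|\lesssim m(u)\lesssim\|\omega u\|,\qquad E_k(u)\lesssim\|u\|_{H^k},\qquad Y_k(f)\lesssim\|\omega^{-1}f\|_{H^k},\\
\min(1,|\eta|)E_k(u)+\|Lu\|_{H^{k-1}}\lesssim\mathcal D_k(u)\lesssim E_{k+1}(u),
\end{gathered}\tag{2.2}$$

$$\|\omega^{-1}(\partial_t-L)(\Phi\psi)\|_{H^k}\lesssim|\psi_t|+|\eta||\psi|\qquad(|\eta|\le1).\tag{2.3}$$

## 3. An energy inequality with a localized error

**Lemma 3.1.** *Fix $\Lambda\ge0$ and $k\ge1$, and let $\mathcal L=L-\Lambda\omega^2$. There is a Hermitian form $Q_k$ with $Q_k(v,v)\asymp\|v\|_{H^k}^2$ such that, for all $v$ and $f$,*

$$\operatorname{Re}Q_k(\mathcal Lv,v)\le-cX_k(v)^2+C\|\omega v\|^2,\qquad|Q_k(f,v)|\lesssim Y_k(f)X_k(v).\tag{3.1}$$

*Proof.* **Step 1.** Let $\alpha=\exp(\pm M\int_0^z\omega^2)$ with $M\geq1$. Choose the sign so that $\alpha'A^1_{11}\le-cM\omega^2\alpha$. A subscript $\alpha$ refers to $L^2(\alpha\,dz)$. We claim that

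$$\operatorname{Re}(\mathcal Pw,w)_\alpha\le-c\|\nabla w^{II}\|_\alpha^2-(cM-C)\|\omega w^I\|_\alpha^2+C_M\|\omega w^{II}\|_\alpha^2,\tag{3.2}$$

with $c$ and $C$ independent of $M$.

Take a finite partition of unity $\sum\chi_i(z)^2=1$ such that $b^{jk}$ is almost constant on each piece and each $\chi_i'$ has compact support. Plancherel's theorem on each piece gives Gårding's inequality in the form
$$\operatorname{Re}\sum(b^{jk}\partial_kh,\partial_jh)\ge c\|\nabla h\|^2-C\|\omega h\|^2.$$
Apply it to $h=\sqrt\alpha\,w^{II}$. Since $\alpha'/\alpha$ and $(b^{jk})'$ are $O(\omega^2)$, the second-order part of $\mathcal P$ contributes at most $-c\|\nabla w^{II}\|_\alpha^2+C_M\|\omega w^{II}\|_\alpha^2$.

The symmetric parts of the $\tilde A^j$ contribute $\frac12\operatorname{Re}((\alpha\tilde A^1)'w,w)$. Their skew parts are $O(\omega^2)$ and have zero $11$ block. After an integration by parts in the $21$ block, the skew parts contribute at most
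$$C\int\alpha\omega^2\big(|w||\nabla w^{II}|+M|w^I||w^{II}|\big).$$
Young's inequality now gives (3.2).

**Step 2.** For $k\geq0$ put $F_k(v,w)=\sum_{|\beta|\le k}(A^0\partial^\beta v,\partial^\beta w)_\alpha$. By (2.1), $A^0\partial^\beta\mathcal Lv=\mathcal P\partial^\beta v+e_\beta$, where

$$|e_\beta|\le C\omega^2\Big(\sum_{|\gamma|\le k}|\partial^\gamma v|+|\nabla^{k+1}v^{II}|\Big).$$

Sum (3.2) over $w=\partial^\beta v$, and fix $M$ large enough to absorb the errors involving $v^I$. Then use the interpolation inequality
$$\|\omega v^{II}\|_{H^k}\le\epsilon\|\nabla v^{II}\|_{H^k}+C_\epsilon\|\omega v\|.$$
The result is

$$\operatorname{Re}F_k(\mathcal Lv,v)\le-c\big(\|\nabla v^{II}\|_{H^k}^2+\|\omega v\|_{H^k}^2\big)+C\|\omega v\|^2.\tag{3.3}$$

**Step 3.** With $\xi=(\xi_1,\eta)$, define the Hermitian forms

$$\mathcal K_\pm(v,w)=\int|\xi|\langle\xi\rangle^{2k-2}\big(-iK_\pm(\xi/|\xi|)\widehat{\chi_\pm v},\widehat{\chi_\pm w}\big)\,d\xi_1.$$

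They satisfy

$$|\mathcal K_\pm(f,v)|\lesssim\|f\|_{H^{k-1}}\|\nabla(\chi_\pm v)\|_{H^{k-1}}.\tag{3.4}$$

Let $L_\pm$ be the limiting constant-coefficient operators. The difference $\chi_\pm\mathcal Lv-L_\pm(\chi_\pm v)$ is bounded in $H^{k-1}$ by $C(\|\nabla v^{II}\|_{H^k}+\|\omega v\|_{H^k})$. Hence (F1) and Young's inequality give

$$\operatorname{Re}\mathcal K_\pm(\mathcal Lv,v)\le-c\|\nabla(\chi_\pm v)\|_{H^{k-1}}^2+C\big(\|\nabla v^{II}\|_{H^k}^2+\|\omega v\|_{H^k}^2\big).$$

Take $Q_k=F_k+\epsilon(\mathcal K_++\mathcal K_-)$ with $\epsilon$ small. This proves the first inequality in (3.1). The second follows from (3.4) and $|(f,\alpha A^0v)|\lesssim\|f\|_*X_1(v)$. ∎

## 4. The weighted resolvent

Assume (D). By (F2), the system (1.2) has an exponential dichotomy on $\mathbb R$, locally uniformly for $\zeta\in\Sigma$. Its Green kernel therefore decays exponentially. Hence

$$(\lambda-L)^{-1}:W^{j,p}(\mathbb R)\to W^{j+1,p}(\mathbb R),\qquad j\ge0,\quad p=1,2,\tag{4.1}$$

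is bounded uniformly on compact subsets of $\Sigma$. It is holomorphic for $\operatorname{Re}\lambda>0$.

**Lemma 4.1.** *For all $\zeta\in\Sigma$,*
$$m\big((\lambda-L)^{-1}g\big)\le C\|\omega^{-1}g\|_{H^1}.$$

*Proof.* Let $u=(\lambda-L)^{-1}g$ and $\rho=|\zeta|$. Intermediate values of $\rho$ are covered by (4.1) and (2.2).

**Large $\rho$.** Pair the equation with $u$ in the form $Q_1$. This gives $X_1(u)^2\lesssim\|u\|^2+\|g\|_{H^1}\|u\|_{H^1}$, so $X_1(u)\lesssim\|u\|+\|g\|_{H^1}$. Since $|\eta|\|u\|+\|Lu\|\lesssim X_1(u)$, we obtain $\rho\|u\|\lesssim\|u\|+\|g\|_{H^1}$. This proves the bound for large $\rho$.

**Small $\rho$.** Normalize $\|\omega^{-1}g\|=1$. We describe the half-line $z\ge0$; the other is symmetric. Let $P(\zeta)$ be the spectral projection of $\mathcal G_+(\zeta)$ onto $\{\operatorname{Re}\mu<-2\theta\}$. It is smooth near $\zeta=0$, and

$$|e^{z\mathcal G_+}P|\lesssim e^{-2\theta z},\qquad|e^{-z\mathcal G_+}(I-P)|\lesssim e^{\theta z/2}.$$

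We make three observations.

(i) Put $\tilde g=T_+^{-1}\mathcal Jg$. The function
$$U_p^+(z)=T_+\Big(\int_0^ze^{(z-z')\mathcal G_+}P\tilde g\,dz'-\int_z^\infty e^{(z-z')\mathcal G_+}(I-P)\tilde g\,dz'\Big)$$
solves (1.2), and $|U_p^+|\lesssim\omega$.

(ii) Every decaying homogeneous solution satisfies $|U(z)|\lesssim e^{\theta z/2}|U(0)|$. Indeed, the stable subspace of $\mathcal G_+$ lies in the spectral subspace for $\{\operatorname{Re}\mu<\theta/4\}$. The latter is smooth near $\zeta=0$, and the bound holds on it uniformly.

(iii) Let $\mathbf\Phi=(\Phi,\partial_z\Phi^{II})$. It decays exponentially, so the columns of $T_+(0,0)^{-1}\mathbf\Phi(0)$ lie in the range of $P(0)$. Thus
$$\mathbf\Phi^+(z,\zeta):=T_+(z,\zeta)e^{z\mathcal G_+(\zeta)}P(\zeta)T_+(0,0)^{-1}\mathbf\Phi(0)=\mathbf\Phi(z)+O(\rho\omega)$$
is a matrix of decaying homogeneous solutions.

Let $\Pi$ be the orthogonal projection of $\mathbb E^+\oplus\mathbb E^-$ onto the $\ell$-dimensional space
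$$\{(\mathbf\Phi^+(0,\zeta)h,\ \mathbf\Phi^-(0,\zeta)h):h\in\mathbb C^\ell\}.$$
By (iii), $\|\Gamma\Pi\|\lesssim\rho$. The map $\Gamma\circ(\rho^{-1}\Pi+I-\Pi)$ is therefore bounded. Its determinant has modulus $\rho^{-\ell}D\ge c$. By Cramer's rule its inverse is bounded, which means that

$$\rho|\Pi\mathbf x|+|(I-\Pi)\mathbf x|\lesssim|\Gamma\mathbf x|.\tag{4.2}$$

Write $U=U_p^\pm+U_h^\pm$ on the two half-lines, and let $\mathbf x=(U_h^+(0),U_h^-(0))$. Continuity of $U$ and (i) give $|\Gamma\mathbf x|\lesssim1$. By (4.2) and (i)–(iii), there is $h\in\mathbb C^\ell$ with

$$\rho|h|\lesssim1,\qquad|U(z)-\mathbf\Phi(z)h|\lesssim e^{\theta|z|/2}.$$

Thus $m(u)\le m(\Phi h)+m(u-\Phi h)\lesssim|\eta||h|+\|\omega(u-\Phi h)\|\lesssim1$. ∎

## 5. The global linear estimate

**Proposition 5.1.** *Assume (S1)–(S3) and let $k\ge1$. Condition (D) holds if and only if all solutions of $u_t=Lu+f$ satisfy*

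$$\sup_{[0,T]}E_k(u)^2+\int_0^T\big(\mathcal D_k(u)^2+|\psi_t|^2\big)\,dt\lesssim E_k(u(0))^2+\int_0^TY_k(f)^2\,dt,\tag{5.1}$$

*uniformly in $T>0$ and $\eta\ne0$.*

*Proof.* Assume (D). Extend $f$ by zero for $t>T$, and call the right side $\mathcal A^2$.

**Step 1: the damped problem.** Take the form $F_0$ constructed for $L$. By (3.3) we can fix $\Lambda$ so large that
$$\operatorname{Re}F_0((L-\Lambda\omega^2)w,w)\le-\|\omega w\|^2.$$
Add a large multiple of $F_0$ to the form $Q_1$ constructed for $L-\Lambda\omega^2$. The sum satisfies (3.1) without the term $C\|\omega v\|^2$. So the solution of
$$u^a_t=(L-\Lambda\omega^2)u^a+f,\qquad u^a(0)=v(0),$$
satisfies
$$\int_0^\infty\|\omega u^a\|_{H^1}^2\,dt\lesssim\int_0^\infty X_1(u^a)^2\,dt\lesssim\mathcal A^2.$$

**Step 2: the local estimate.** Put $\psi^0=e^{-t|\eta|}\psi(0)$. Then
$$\int_0^\infty\big(|\psi^0_t|^2+|\eta|^2|\psi^0|^2\big)dt=|\eta||\psi(0)|^2.$$
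The function $u^b=u-u^a-\Phi\psi^0$ has zero initial data and solves

$$(\partial_t-L)u^b=g:=\Lambda\omega^2u^a-(\partial_t-L)(\Phi\psi^0).$$

By Step 1 and (2.3), $\|\omega^{-1}g\|_{L^2_tH^1}\lesssim\mathcal A$.

For large $\operatorname{Re}\lambda$ the Laplace transform of $u^b$ is $(\lambda-L)^{-1}\hat g(\lambda)$. This expression is holomorphic on $\operatorname{Re}\lambda>0$. By Lemma 4.1, its $m$-norm is bounded by $C\mathcal A$ in $L^2$ on every vertical line in that half-plane. The Hilbert-space Paley–Wiener theorem gives $\|m(u^b)\|_{L^2_t}\lesssim\mathcal A$.

The same bound holds for $u^a$ and $\Phi\psi^0$. Since $\psi_t=\pi Lu+\pi f$, (2.2) yields

$$\int_0^\infty\big(m(u)^2+|\psi_t|^2\big)dt\lesssim\mathcal A^2.\tag{5.2}$$

**Step 3: the global estimate.** We have $v_t=Lv+f-(\partial_t-L)(\Phi\psi)$. By Lemma 3.1 and (2.3),

$$\frac d{dt}\big(Q_k(v,v)+|\eta||\psi|^2\big)+cX_k(v)^2\lesssim m(u)^2+|\psi_t|^2+Y_k(f)^2.$$

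Integrating and using (5.2) proves (5.1).

**The converse.** Assume (5.1). Let $\zeta$ range over a bounded set, with $\operatorname{Re}\lambda>0$ and $\eta\neq0$. Given $\mathbf x\in\mathbb E^+\oplus\mathbb E^-$, let $u^\pm$ be the corresponding homogeneous solutions on $\mathbb R$. Put $u=\chi_+u^++\chi_-u^-$. Then $g=(\lambda-L)u$ is supported in $[-1,1]$, and $Y_k(g)\lesssim|\Gamma\mathbf x|$.

Apply (5.1) to $e^{\lambda t}u$ and let $T\to\infty$. This gives $\|\omega v\|+|\zeta||\psi|\lesssim|\Gamma\mathbf x|$. The ODE also gives
$$|\mathbf x|\lesssim\|u\|_{L^2(1<|z|<2)}\lesssim\|\omega v\|+|\psi|.$$
So $|\Gamma\mathbf x|\gtrsim|\zeta||\mathbf x|$ for all $\mathbf x$. Moreover $|\Gamma\mathbf x|\gtrsim|\mathbf x|$ on the subspace $\{\psi=0\}$, which has codimension at most $\ell$. The product of the singular values of $\Gamma$ is therefore at least $c|\zeta|^\ell$. Since $D$ is continuous on $\Sigma$, (D) follows. ∎

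## 6. Linear decay

From now on we assume (D).

**Lemma 6.1.** *Let $0<|\eta|\le1$, $t\ge1$ and $u=S(t)f$. Then*

$$\begin{aligned}
E_1(u)&\lesssim t^{-1/4}e^{-c|\eta|^2t}\|f\|_{L^1}+t^{-\frac{d-1}2}\|f\|_{H^2},\\
|\pi u|&\lesssim\Big(1+\log_+\frac1{|\eta|^2t}\Big)e^{-c|\eta|^2t}\|f\|_{L^1}+t^{-\frac{d-1}2}\|f\|_{H^2}.
\end{aligned}$$

*Proof.* **Step 1: two consequences of (5.1).** This step applies to every $\eta\ne0$. By (5.1), $S(t)$ is uniformly bounded in the norm $E_k$. Hence

$$tE_k(S(t)w)^2\lesssim\int_0^tE_k(S(\tau)w)^2d\tau.$$

By (2.2) and (5.1), the right side is at most $C\min(1,|\eta|)^{-2}E_k(w)^2$. So the norm halves in a time $C\min(1,|\eta|)^{-2}$, and

$$E_k(S(t)w)\lesssim e^{-c\min(1,|\eta|^2)t}E_k(w).\tag{6.1}$$

Now replace $w$ by $Lw$ in the first display. Use $E_k(LS(\tau)w)\lesssim\mathcal D_{k+1}(S(\tau)w)$ and (5.1). Combining the result with (6.1) gives

$$E_k(LS(t)w)\lesssim t^{-1/2}e^{-c\min(1,|\eta|^2)t}E_{k+1}(w).\tag{6.2}$$

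**Step 2: the resolvent on the real axis.** For $\kappa>0$ let $R_\kappa=(\kappa-L)^{-1}=\int_0^\infty e^{-\kappa\tau}S(\tau)\,d\tau$. Then

$$E_k(R_\kappa g)\lesssim\kappa^{-1}\|g\|_{H^k},\qquad E_k(R_\kappa g)\lesssim\kappa^{-1/2}Y_k(g).\tag{6.3}$$

The first bound follows from (6.1). For the second, apply (5.1) with zero data and forcing $e^{-\kappa(T-\tau)}g$, and let $T\to\infty$.

Suppose until Step 4 that $\|f\|_{L^1\cap H^3}\le1$. We claim that

$$E_2(R_\kappa f)\lesssim\kappa^{-1/2}\qquad(|\eta|\le\kappa\le2).\tag{6.4}$$

Let $F=(e^{-\kappa z}\mathbf 1_{z>0})*f$, so that $F'+\kappa F=f$. Then
$$\|F\|_{L^\infty}+\|F'\|_{H^3}\lesssim1,\qquad\|F\|\lesssim\kappa^{-1/2}.$$
Set $h=\sum_\pm\chi_\pm A^1(W_\pm)^{-1}A^0(W_\pm)F$. By (2.1), $(\kappa-L)h=f+e_1+e_2$, where

$$e_1=O(\kappa)F+O(\kappa)F',\qquad e_2=O(\omega^2)F+O(\omega^2)F'+\partial_z\big(O(1)F'\big).$$

Thus $\|e_1\|_{H^2}\lesssim\kappa^{1/2}$ and $Y_2(e_2)\lesssim1$. Since $R_\kappa f=h-R_\kappa e_1-R_\kappa e_2$, the bounds (6.3) give (6.4).

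Write $u=(\kappa-L)S(t)R_\kappa f$ with $\kappa=\max(|\eta|,t^{-1/2})$. By (6.1), (6.2) and (6.4),

$$E_1(u)\lesssim\kappa^{1/2}e^{-c|\eta|^2t}\lesssim t^{-1/4}e^{-c'|\eta|^2t}.\tag{6.5}$$

**Step 3: the front.** If $|\eta|^2t\ge1$, the bound on $\pi u$ follows from (6.5) and $|\pi u|\le|\eta|^{-1/2}E_1(u)$.

Let $|\eta|^2t<1$, and put $I_\kappa=\kappa R_\kappa$. For any $w$, the bound on $\psi_t$ in (5.1) gives

$$|\pi(I-I_\kappa)w|=\Big|\int_0^\infty e^{-\kappa\tau}\partial_\tau\pi S(\tau)w\,d\tau\Big|\lesssim\kappa^{-1/2}E_1(w).\tag{6.6}$$

Let $\kappa_j=2^j|\eta|$, and choose $j_0$ with $t^{-1/2}\le\kappa_{j_0}<2t^{-1/2}$. The resolvent identity reads $I_{2\kappa}-I_\kappa=(I-I_{2\kappa})I_\kappa$. Therefore

$$u=I_{\kappa_0}u+\sum_{j<j_0}(I-I_{\kappa_{j+1}})I_{\kappa_j}u+(I-I_{\kappa_{j_0}})u.$$

By (6.1) and (6.4), $E_1(I_{\kappa_j}u)\lesssim\kappa_j^{1/2}$. Apply $\pi$ to the sum. The first term is $O(1)$ by the definition of $E_1$. Each middle term is $O(1)$ by (6.6). The last is $O(1)$ by (6.5) and (6.6). Hence $|\pi u|\lesssim2+j_0$, as required.

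**Step 4: rough data.** Choose polynomials with $1=X^4P_1(X)+(1-X)^dP_2(X)$. Put $R=R_1$, so that $I-R=-LR$. Then

$$f=R^4P_1(R)f+(-L)^dg,\qquad g=R^dP_2(R)f.$$

By (4.1), the first term is bounded in $W^{4,1}\subset L^1\cap H^3$ by $C\|f\|_{L^1}$. Steps 2 and 3 apply to it. For the second term, use (2.2), then (6.2) $d-1$ times, and then (4.1):

$$\|L^dS(t)g\|_{H^1}\lesssim E_3(L^{d-1}S(t)g)\lesssim t^{-\frac{d-1}2}\|g\|_{H^{d+2}}\lesssim t^{-\frac{d-1}2}\|f\|_{H^2}.\qquad∎$$

We now return to functions on $\mathbb R^d$.

**Corollary 6.2.** *If $\|f\|_{L^1\cap H^{s-1}}\le1$, then $u=S(t)f$ satisfies*

$$E_1(u)\lesssim\langle t\rangle^{-\frac d4},\qquad\|u\|+\|\pi u\|\lesssim\langle t\rangle^{-\frac{d-1}4},\qquad\|u\|_{L^\infty}+\|\pi u\|_{L^\infty}\lesssim\langle t\rangle^{-\frac{d-1}2}.$$

*Proof.* Note that $s-1\ge2$ and $H^{s-1}\subset L^\infty$. This settles $t\le1$. By (6.1), the part with $|\eta|>1$ decays exponentially in $H^{s-1}$.

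For $|\eta|\le1$, use Lemma 6.1 and $\|\hat f(\cdot,\eta)\|_{L^1_z}\lesssim\|f\|_{L^1}$. Taking $L^2_\eta$ norms gives the first two bounds. Taking $L^1_\eta$ norms and using $H^1(\mathbb R)\subset L^\infty$ gives the third. The logarithm is locally square integrable in the variable $\eta\sqrt t$, so it causes no loss. ∎

## 7. Nonlinear stability

### 7.1. The perturbation equation

The map $\delta\mapsto\int\varphi(\bar W^\delta-\bar W)\,dz$ has derivative $I$ at $0$. Reparametrize the family so that this map is the identity. This does not change $\Phi$. Given a solution $W$ close to $\bar W$, define

$$\delta=\pi(W-\bar W),\qquad V=W-\bar W^\delta,\qquad u=\Phi\delta+V.$$

Then $\pi V=0$, so the decomposition of $u$ is $(\psi,v)=(\delta,V)$.

The function $\delta$ has Fourier support in the unit ball. By Bernstein's inequalities, $\|\partial_y^\beta\delta\|_{L^p}\lesssim\|\delta\|_{L^p}$ and $\|\delta\|_{L^\infty}\lesssim\|\delta\|$. The same holds for $\nabla_{t,y}\delta$. Also

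$$W-\bar W-u=\bar W^\delta-\bar W-\Phi\delta=O(\omega^2|\delta|^2).\tag{7.1}$$

In particular, $u(0)$ differs from $W_0-\bar W$ by $O(\varepsilon^2)$ in $L^1\cap H^s$.

Write $X=X_s(V)$, $\mathcal D=\mathcal D_s(u)$ and $\vartheta=\|V\|_{H^s}+\|\delta\|_{L^\infty}$.

**Lemma 7.1.** *While $\vartheta$ is small, $u_t-Lu=N=N^a+N^b$, where*

$$\|N^a\|_{L^1\cap H^{s-1}}\lesssim\|V\|_{H^s}\mathcal D,\qquad\|\omega^{-1}N^b\|_{H^{s-1}}\lesssim\|\delta\|_{L^\infty}\mathcal D,\qquad\|N^b\|_{L^1}\lesssim\|\delta\|\,\mathcal D.\tag{7.2}$$

*Moreover, there is a functional $\mathcal E\asymp\|V\|_{H^s}^2$ with*

$$\frac d{dt}\mathcal E+cX^2\le C\,m(u)^2.\tag{7.3}$$

*Proof.* Write (1.1) as $W_t=\mathcal N(W)$. Then

$$N=\big[\mathcal N(\bar W^\delta+V)-\mathcal N(\bar W^\delta)-LV\big]+\big[\mathcal N(\bar W^\delta)-L(\Phi\delta)\big]-(\partial_\delta\bar W^\delta-\Phi)\delta_t.$$

For constant $\delta$ we have $\mathcal N(\bar W^\delta)=0$. So every term of $\mathcal N(\bar W^{\delta(t,y)})$ contains a derivative of $\delta$. By Taylor's formula, $N$ is a sum of terms of two kinds:

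- (a) $V\nabla V$, $\ V\nabla^2V^{II}$, $\ \nabla V\nabla V$, or $\omega^2VV$.
- (b) $\omega^2pq$, with $p\in\{\delta,\nabla\delta,\nabla^2\delta\}$ and $q\in\{V,\nabla V,\nabla^2V^{II},\nabla\delta,\nabla^2\delta,\delta_t\}$.

Their coefficients are smooth functions of $(z,\delta,\nabla\delta,\nabla^2\delta,V)$, bounded together with their derivatives. Let $N^a$ and $N^b$ be the sums of the terms of each kind.

The space $H^{s-1}$ is an algebra. Together with the Cauchy–Schwarz and Bernstein inequalities, this gives (7.2) with $\mathcal D+\|\delta_t\|$ in place of $\mathcal D$. From $\delta_t=\pi Lu+\pi N$ and the smallness of $\vartheta$ we obtain

$$\|\delta_t\|\lesssim m(u)+\vartheta X\lesssim\mathcal D.\tag{7.4}$$

This proves (7.2).

To prove (7.3), pair the equation $V_t=LV+N-(\partial_t-L)(\Phi\delta)$ with $V$ in $Q_s$. By (3.1), (2.3) and (7.4),

$$\tfrac12\tfrac d{dt}Q_s(V,V)+cX^2\le Cm(u)^2+\operatorname{Re}Q_s(N,V).$$

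We estimate the pieces of $Q_s(N,V)$ in turn.

*Order zero.* Since $1\le d/2\le s-1$, the inequality $\|h\|_{L^4}^2\lesssim\|h\|\|h\|_{\dot H^{d/2}}$ gives $\|V\|_{W^{1,4}}^2\lesssim\vartheta X$. Hence $\int|N^a||V|\lesssim\vartheta X^2$. Also $\int|N^b||V|\le\|\omega^{-1}N^b\|\|\omega V\|\lesssim\vartheta\mathcal D^2$.

*Terms with no loss of derivatives.* We have $\|N\|_{H^{s-1}}X\lesssim\vartheta\mathcal D^2$. This bounds the $\mathcal K_\pm$ terms, by (3.4), and the terms with $1\le|\beta|\le s-1$. After one integration by parts it also bounds the $II$-component with $|\beta|=s$.

*The $I$-component with $|\beta|=s$.* Put $w=\partial^\beta V^I$ and $a^j=(A^0_{11})^{-1}A^j_{11}$. Evaluate unbarred coefficients at $W$ and barred ones at $\bar W$. The first block of (1.1) has no second derivatives and no quadratic gradient terms. Therefore
$$N^I=-\sum(a^j-\bar a^j)\partial_jV^I+O_{H^s}(\vartheta\mathcal D).$$
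The standard commutator estimate gives

$$\partial^\beta N^I=-\sum(a^j-\bar a^j)\partial_jw+O_{L^2}(\vartheta\mathcal D),\qquad w_t=-\sum a^j\partial_jw+O_{L^2}(\mathcal D).$$

Define

$$\mathcal E=Q_s(V,V)+\sum_{|\beta|=s}\big((A^0_{11}-\bar A^0_{11})\partial^\beta V^I,\partial^\beta V^I\big)_\alpha.$$

The time derivative of $A^0_{11}$ contributes at most $C\|W_t\|_{L^\infty}\|w\|^2\lesssim\mathcal D\cdot\vartheta X$. The remaining terms of $\frac12\mathcal E'$ that contain $\partial_jw$ add up to

$$-\sum_j\big((A^j_{11}-\bar A^j_{11})\partial_jw,w\big)_\alpha.$$

By symmetry and an integration by parts, this is $O(\vartheta X^2)$.

All errors are thus $O(\vartheta\mathcal D^2)$. Since $\mathcal D^2\le X^2+m(u)^2$, (7.3) follows. ∎

We have $\|V\|_{H^s}^2\lesssim X^2+\|V\|^2$ and $m(u)+\|V\|\lesssim E_1(u)$. So (7.3) also gives

$$\frac d{dt}\mathcal E+c\,\mathcal E\le C\,E_1(u)^2.\tag{7.5}$$

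### 7.2. Proof of Theorem 1

On an interval of existence $[0,T]$, define

$$\mathcal M=\sup_{0\le t\le T}\Big\{\langle t\rangle^{\frac d4}\big(E_s(u(t))+\|\mathcal D\|_{L^2(t,T)}\big)+\langle t\rangle^{\frac{d-1}4}\|\delta(t)\|\Big\}.$$

This is continuous in $T$, and it is $O(\varepsilon)$ at $T=0$. We show that $\mathcal M\lesssim\varepsilon+\mathcal M^2$ while $\mathcal M$ is small.

Let $\mathfrak n(t)=\|N(t)\|_{L^1\cap H^{s-1}}$. By (7.2),

$$\|\mathfrak n\|_{L^2(t,T)}\lesssim\mathcal M^2\langle t\rangle^{-\frac{2d-1}4}.$$

Since $(2d-1)/4>1/2$, the Cauchy–Schwarz inequality on dyadic intervals gives $\|\mathfrak n\|_{L^1(0,T)}\lesssim\mathcal M^2$. Let $\frac14\le a\le\frac{d-1}2$. Splitting the integral at $t/2$, we obtain

$$\int_0^t\langle t-\tau\rangle^{-a}\mathfrak n(\tau)\,d\tau\lesssim\mathcal M^2\Big(\langle t\rangle^{-a}+\langle t\rangle^{\frac14-\frac{2d-1}4}\Big)\lesssim\mathcal M^2\langle t\rangle^{-a}.\tag{7.6}$$

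For $d\ge2$, all three exponents in Corollary 6.2 lie in this range. Duhamel's formula therefore bounds $E_1(u)$ and $\|\delta\|$, and (7.5) upgrades $E_1$ to $E_s$:

$$E_s(u(t))\lesssim(\varepsilon+\mathcal M^2)\langle t\rangle^{-\frac d4},\qquad\|\delta(t)\|\lesssim(\varepsilon+\mathcal M^2)\langle t\rangle^{-\frac{d-1}4}.\tag{7.7}$$

It remains to bound the dissipation. By (7.2) and dyadic summation,

$$\int_t^T\|N^a\|_{H^1}\,d\tau\lesssim\mathcal M^2\langle t\rangle^{\frac12-\frac d2}\le\mathcal M^2\langle t\rangle^{-\frac d4},\qquad\|Y_1(N^b)\|_{L^2(t,T)}\lesssim\mathcal M^2\langle t\rangle^{-\frac d4}.$$

Apply (5.1) on $[t,T]$ with $k=1$ and forcing $N^b$. The contribution of $N^a$ is estimated by Duhamel's formula, Minkowski's inequality and the homogeneous case of (5.1). This gives
$$\|m(u)\|_{L^2(t,T)}\lesssim(\varepsilon+\mathcal M^2)\langle t\rangle^{-d/4}.$$
Integrating (7.3) over $[t,T]$ and using (7.7) gives the same bound for $\|\mathcal D\|_{L^2(t,T)}$.

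Hence $\mathcal M\lesssim\varepsilon+\mathcal M^2$. By continuity and (F3), the solution is global and $\mathcal M\lesssim\varepsilon$. This proves (1.3). Corollary 6.2, (7.6) and (7.1) give (1.4) for $p=2$ and $p=\infty$. Interpolation gives the other values of $p$. ∎

**Remark 7.2.** Let $u_{\rm lin}=S(t)(W_0-\bar W)$. The same estimates show that
$$\|V-(I-\Phi\pi)u_{\rm lin}\|\lesssim\varepsilon^2\langle t\rangle^{-\frac d4},\qquad\|W-\bar W-u_{\rm lin}\|_{L^p}\lesssim\varepsilon^2\langle t\rangle^{-\frac{d-1}2(1-\frac1p)}.$$

### 7.3. Proof of Theorem 2

For $d\ge3$ the function $|\eta|^{-1}$ is locally integrable on $\mathbb R^{d-1}$. Hence $\|\delta\|_{L^\infty}\lesssim\||\nabla_y|^{1/2}\delta\|$, and so $\vartheta\lesssim E_s(u)$. Sobolev's inequality gives $\|N^a\|_*\lesssim\|N^a\|_{L^{2d/(d+2)}}$. By (7.2),

$$Y_1(N)\lesssim E_s(u)\,\mathcal D.$$

Let $\mathcal M=\sup_{[0,T]}E_s(u)+\|\mathcal D\|_{L^2(0,T)}$. Estimate (5.1) with $k=1$, followed by (7.3), gives $\mathcal M\lesssim\varepsilon+\mathcal M^2$. So $\mathcal M\lesssim\varepsilon$. By (7.4), $\|\delta(t)\|\lesssim\varepsilon\langle t\rangle^{1/2}$. Thus $W-\bar W$ stays small in $L^\infty$, and it stays bounded in $H^s$ on bounded intervals. By (F3) the solution is global.

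For $t\ge t_0$, (5.1) gives
$$E_1(u(t))\le E_1(S(t-t_0)u(t_0))+C\|\mathcal D\|_{L^2(t_0,\infty)}.$$
The first term tends to $0$ as $t\to\infty$, by (6.1) and dominated convergence in $\eta$. Letting $t_0\to\infty$ shows that $E_1(u(t))\to0$. Therefore $\|\delta\|_{L^\infty}\to0$, and (7.5) gives $\|V\|_{H^s}\to0$. ∎

## 8. Proof of Theorem 3

### 8.1. The system

Choose real symmetric $n_0\times n_0$ Clifford matrices $J_2,\dots,J_d$, so that $J(\eta)=\sum\eta_jJ_j$ satisfies $J(\eta)^2=|\eta|^2I$. One can take $n_0=1$ for $d=2$ and $n_0=2$ for $d=3$. Fix a unit vector $e\in\mathbb R^{n_0}$ and a small $\sigma>0$. For $a,b\in\mathbb R$ and $p,q\in\mathbb R^{n_0}$, consider

$$\begin{aligned}
a_t+\partial_z\Big(\tfrac{a^2-b^2}2+\tfrac{1+a}2\,e\cdot q\Big)&=\Delta a,\\
b_t-\partial_z(ab)&=\Delta b,\\
p_t+\partial_zp+J(\nabla_y)\Big(\tfrac{1-a}2\,q+\sigma(3a-a^3)e\Big)&=\Delta p,\\
q_t-\partial_zq+J(\nabla_y)\Big(\tfrac{1-a}2\,p\Big)&=\Delta q.
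\end{aligned}\tag{8.1}$$

This couples the complex Burgers equation of [LZ] to a wave field. The profile is $\bar W=(\bar a,0,0,0)$ with $\bar a=-\tanh(z/2)$. We take $\ell=1$ and $\Phi=\bar W'$.

At $W_+$ the flux Jacobians are symmetric. At $W_-$ the transverse Jacobians vanish, and the normal Jacobian is diagonalizable with eigenvalues $\pm1$. Multiply the system by a smooth symmetric positive matrix that symmetrizes this Jacobian at $W_-$ and equals $I$ at $W_+$. Then (S1)–(S3) hold with $r=n=2+2n_0$.

There are $1+n_0$ incoming characteristics on each side, so $n$ in total. The shock is therefore undercompressive. At $W_-$ the characteristic roots $\pm\xi_1$ cross at $\xi_1=0$ with opposite normal velocities, so (H4′) fails.

Put $\nu=\lambda+|\eta|^2$ and $J=J(\eta)$. The eigenvalue equations are

$$\begin{aligned}
\nu a+\big(\bar aa+\tfrac{1+\bar a}2e\cdot q\big)'&=a'',&\qquad\nu p+p'+iJ\big(\tfrac{1-\bar a}2q+3\sigma(1-\bar a^2)ae\big)&=p'',\\
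\nu b-(\bar ab)'&=b'',&\nu q-q'+iJ\tfrac{1-\bar a}2p&=q''.
\end{aligned}\tag{8.2}$$

### 8.2. Verification of (D)

**Frequencies away from zero.** Let $\sigma=0$ and $\zeta\in\Sigma$, so that $\nu\ne0$ and $\operatorname{Re}\nu\ge0$. For a decaying solution, the $L^2$ identity
$$\operatorname{Re}\nu\,\|(p,q)\|^2+\|(p,q)'\|^2=0$$
gives $p=q=0$. Then $a$ and $b$ have zero integral. Their decaying primitives $h$ solve $\nu h\pm\bar ah'=h''$. Thus $(|h|^2)''\mp\bar a(|h|^2)'\ge0$, and $h=0$ by the maximum principle.

The large-frequency part of Lemma 4.1 does not use (D), and it is uniform for small $\sigma$. By continuity, for each $\rho_0>0$ we have $D>0$ on $\Sigma\cap\{|\zeta|\ge\rho_0\}$ once $\sigma$ is small. It remains to treat $|\zeta|\le\rho_0$ for some $\rho_0$ independent of $\sigma$. By continuity we may assume $\eta\ne0$. Put $\rho=|\nu|+|\eta|\asymp|\zeta|$.

**The slow modes.** The invariant subspace of $\mathcal G_\pm$ for the eigenvalues near $0$ is a graph over $(a,b,p,q)$ and is smooth in $(\nu,\eta)$. Its decaying part is given by

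$$p=0,\ \ a=-\tfrac12e\cdot q\quad\text{at }-\infty,\qquad\qquad a=0,\ \ q=Zp\quad\text{at }+\infty.\tag{8.3}$$

To find $Z$, substitute $(p,q)e^{-\mu z}$ with $\operatorname{Re}\mu>0$ and $\mu=O(\rho)$. This gives

$$\tilde\nu:=\nu-\mu^2,\qquad\mu^2=\tilde\nu^2+|\eta|^2,\qquad Z=-\frac{iJ}{\tilde\nu+\mu}.$$

The $L^2(0,\infty)$ identity for this mode gives $|q|^2-|p|^2\le2|\mu|(|p|^2+|q|^2)$. Hence $\|Z\|\le2$ for small $\rho$.

Now regard $Z$ in (8.3) as an independent matrix parameter with $\|Z\|\le2$. By (F2), the spaces $\mathbb E^\pm$ have uniformly well-conditioned bases that are smooth in $(\nu,\eta,Z,\sigma)$ for $(\nu,\eta,\sigma)$ near $0$. We choose these bases to contain the vectors $\mathbf\Phi^\pm(0,\zeta)$ of Lemma 4.1(iii). Their determinant $\mathbf D$ is smooth, and $|\mathbf D|\asymp D$ at the true value of $Z$.

**Expansion of $\mathbf D$.** Introduce the fluxes
$$\mathsf f_a=\bar aa+\tfrac{1+\bar a}2e\cdot q-a',\quad\mathsf f_b=-\bar ab-b',\quad\mathsf f_p=p-p',\quad\mathsf f_q=-q-q'.$$
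At $\zeta=0$ they are constant in $z$. By (8.3), at $\zeta=0$,

$$\mathsf f_a=0,\ \ \mathsf f_q=-Z\mathsf f_p\ \text{ on }\mathbb E^+,\qquad\qquad\mathsf f_p=0,\ \ 2\mathsf f_a=-e\cdot\mathsf f_q\ \text{ on }\mathbb E^-.$$

An element of $\mathbb E^+\cap\mathbb E^-$ gives a bounded solution with $\mathsf f_a=\mathsf f_p=\mathsf f_q=0$. So $p=q=0$, and $a$ is a multiple of $\bar a'$. Also $(\bar a'b)'=-\mathsf f_b\,\bar a'$. Integrating over $\mathbb R$ gives $\mathsf f_b=0$, and then $b=0$.

The intersection is therefore spanned by $\mathbf\Phi(0)$. It follows that $\mathbb E^++\mathbb E^-$ is the kernel of the functional

$$l=2\mathsf f_a+e\cdot(\mathsf f_q+Z\mathsf f_p).$$

Integrate (8.2) for $\mathbf\Phi^\pm$ over the two half-lines. The jump $(\mathbf\Phi^+-\mathbf\Phi^-)(0,\zeta)$ then has fluxes
$$(\mathsf f_a,\mathsf f_p,\mathsf f_q)=(-2\nu,\,-4i\sigma Je,\,0)+O(\rho^2).$$
In $\mathbf D$, subtract the column $\mathbf\Phi^-$ from the column $\mathbf\Phi^+$. At $\zeta=0$ the other columns form a basis of $\ker l$. Hence

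$$\mathbf D=d_0(Z,\sigma)\big(\nu+i\sigma\,e\cdot ZJe\big)+\mathcal R,\qquad|d_0|\ge c,$$

where $\mathcal R$ is smooth and vanishes to second order at $(\nu,\eta)=0$.

When $\nu=\sigma=0$, the function $\Phi$ solves (8.2) for every $\eta$. So $\mathbf D$ and $\mathcal R$ vanish there. It follows that

$$\mathcal R=O(|\nu|\rho+\sigma\rho^2).$$

**The lower bound.** At the true value of $Z$ we have $ie\cdot ZJe=|\eta|^2/(\tilde\nu+\mu)$. This has modulus at most $2|\eta|$. There are two cases.

- If $|\nu|\ge4\sigma|\eta|$, then $|\nu+i\sigma e\cdot ZJe|\ge|\nu|/2\gtrsim\sigma\rho$, and $\mathcal R=O(|\nu|\rho)$.
- If $|\nu|<4\sigma|\eta|$, then $\tilde\nu+\mu=|\eta|(1+O(\sigma+\rho))$. Hence $\operatorname{Re}(\nu+i\sigma e\cdot ZJe)\ge\sigma|\eta|/2$, and $\mathcal R=O(\sigma\rho^2)$.

In both cases $D\ge c\sigma\rho$ for $|\zeta|\le\rho_0$, with $\rho_0$ independent of small $\sigma$. This proves (D), and with it Theorem 3(a).

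### 8.3. Optimality of the rates

By Remark 7.2, it is enough to prove lower bounds for the linear equation at each large time $T$. The data may depend on $T$, provided they are bounded in $L^1\cap H^s$.

**The exponent $d/4$.** Take $f\in C_c^\infty$ with $\int f\ne0$. The Fourier energy identity at $W_+$ gives $|\widehat{e^{TL_+}f}|\ge ce^{-C|\xi|^2T}|\hat f|$. Hence $\|e^{TL_+}f\|\ge cT^{-d/4}$.

Let $f^R=f(z-R,y)$. As $R\to+\infty$, both $(L-L_+)e^{tL_+}f^R$ and $\pi e^{tL_+}f^R$ tend to $0$ in $L^2$, uniformly for $t\le T$. By Duhamel's formula, $\|(I-\Phi\pi)S(T)f^R\|\to\|e^{TL_+}f\|$. This argument applies to every shock covered by Theorem 1.

**The exponents in (1.4).** Consider (8.1). Let $\Theta$ be the one-dimensional heat kernel, and set

$$H(t,z)=\int_{z+T-t}^\infty\Theta(1+t,z')\,dz',\qquad a^0=-\partial_z\Big(\frac H{1+e^z}\Big).$$

We have $H_t+H_z=H_{zz}$ and $(1+e^z)^{-1}=(1+\bar a)/2$. A direct calculation gives $a^0_t+(\bar aa^0)_z=a^0_{zz}$. The data $a^0(0)$ are bounded in $L^1\cap H^s$, uniformly in $T$. As $T\to\infty$, $a^0(T)\to-\bar a'/4$ locally uniformly. For $0\le t\le T$, the function $H$ and its $z$-derivatives are $O(e^{-(z+T-t)/\sqrt T})$.

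Fix $0<|\eta|\le1$ and put $u^0=e^{-|\eta|^2t}(a^0,0,0,0)$. This solves the linearized system up to the error $3i\sigma(1-\bar a^2)e^{-|\eta|^2t}a^0Je$ in the $p$-equation. The $Y_1$ norm of this error is $O(|\eta|e^{-(T-t)/\sqrt T})$. By (5.1), the function $\psi^1=\pi(S(t)u^0(0)-u^0(t))$ satisfies

$$\|\psi^1_t\|_{L^2(0,t)}\lesssim|\eta|\,T^{1/4}e^{-(T-t)/\sqrt T}\qquad(t\le T).$$

Summing over intervals of length $\sqrt T$ gives $|\psi^1(T)|\lesssim|\eta|\sqrt T$. Hence, for large $T$ and a small fixed $c_0$,

$$\operatorname{Re}\pi S(T)u^0(0)\le-\tfrac18\qquad\text{for }0<|\eta|\le c_0T^{-1/2}.$$

Take $f_T=(a^0(0,z)g(y),0,0,0)$, where $g$ is a real Schwartz function with $\hat g=1$ near $0$. Let $\gamma\neq0$ be a Schwartz function whose Fourier transform is nonnegative and supported in $\{|\eta|\le c_0\}$. The pairing of $S(T)f_T$ with $\varphi(z)\gamma(y/\sqrt T)$ has modulus at least $c>0$. Hölder's inequality gives

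$$\|S(T)f_T\|_{L^p}\ge c\,T^{-\frac{d-1}2(1-\frac1p)},\qquad2\le p\le\infty.$$

This proves Theorem 3(b). ∎
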